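\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathop{\mathrm{E}}\nolimits}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\mc}{\mathcal}
\newcommand{\plog}{\mathrm{poly}(\log n)}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Dec}{\mathrm{Dec}}

\begin{document}
\title{Almost Polynomial Hardness of Finding Independent Sets\\ in Exactly Colorable Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Khot and Saket showed that an independent set of $N/2^{(\log N)^{1-\gamma}}$ vertices is quasi-NP-hard to find in an $N$-vertex $4$-uniform hypergraph which becomes $2$-colorable once a few vertices are deleted. We obtain hardness of this strength for hypergraphs that are colorable with no deletions. For every constant $\gamma>0$ we prove the following.
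\begin{itemize}
\item In a $2$-colorable $7$-uniform hypergraph it is quasi-NP-hard to find an independent set of $N/2^{(\log N)^{1-\gamma}}$ vertices. For uniformity $O(1/\gamma)$ the same task is NP-hard.
\item In a $2$-colorable $4$-uniform hypergraph it is quasi-NP-hard to find an independent set of $N/2^{(\log N)^{1/2-\gamma}}$ vertices.
\item The theorem of Khot and Saket holds under the additional promise that the whole hypergraph is $5$-colorable.
\end{itemize}
For $2$-colorable hypergraphs of constant uniformity the best previous factor was $2^{(\log N)^{1/10-o(1)}}$, at uniformity $8$. At uniformity $4$, and for NP-hardness, only polylogarithmic factors were known. A polynomial factor remains open.
\end{abstract}

\section{Introduction}
A hypergraph is \emph{$k$-uniform} if each hyperedge has $k$ vertices. A set of vertices is \emph{independent} if it contains no hyperedge, and the hypergraph is \emph{$q$-colorable} if its vertices split into $q$ independent sets. A $2$-colorable hypergraph on $N$ vertices thus has an independent set of $N/2$ vertices. Yet for $k\ge3$ the known efficient algorithms guarantee only $N^{1-\Omega(1)}$.

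Khot and Saket~\cite{KS14a} came close to explaining this. Their main theorem gives a quasi-NP-hardness\footnote{That is, hardness under a deterministic reduction from $3$SAT running in time $2^{\plog}$.} factor of $2^{(\log N)^{1-\gamma}}$ for $4$-uniform hypergraphs. However, their hypergraphs are only \emph{almost} $2$-colorable: a $2^{-(\log N)^\xi}$ fraction of the vertices must first be deleted. Their reduction cannot avoid this, because its hyperedges are linear equations over $\F_2$, which are easy to solve when they are all satisfiable. Our first result achieves the same factor with exact $2$-colorability and, at a larger uniformity, with a polynomial time reduction.

\begin{theorem}\label{thm-1}
For every constant $\gamma\in(0,1)$, finding an independent set of $N/2^{(\log N)^{1-\gamma}}$ vertices in a $2$-colorable $k$-uniform hypergraph on $N$ vertices is
\begin{enumerate}
\item[(a)] quasi-NP-hard for $k=7$, and
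\item[(b)] NP-hard for some constant $k=O(1/\gamma)$.
\end{enumerate}
\end{theorem}
Part (a) improves both the exponent $1/10-o(1)$ and the uniformity $8$ of Huang~\cite{Huang}. To our knowledge, part (b) is the first super-polylogarithmic NP-hardness for constant uniformity and constantly many colors.

Our second result keeps both the uniformity $4$ and the two colors, at the cost of half the exponent. The earlier factors for this case were polylogarithmic~\cite{Saket,Bhangale}.

\begin{theorem}\label{thm-2}
For every constant $\gamma>0$, it is quasi-NP-hard to find an independent set of $N/2^{(\log N)^{1/2-\gamma}}$ vertices in a $2$-colorable $4$-uniform hypergraph on $N$ vertices.
\end{theorem}

Our last result keeps every parameter of the main theorem of \cite{KS14a} and adds exact colorability with five colors.

\begin{theorem}\label{thm-3}
For every constant $\gamma>0$ there is a constant $\xi>0$ for which the following is quasi-NP-hard. Given a $4$-uniform hypergraph on $N$ vertices which is $5$-colorable, and which becomes $2$-colorable on deleting a $2^{-(\log N)^\xi}$ fraction of its vertices, find an independent set of $N/2^{(\log N)^{1-\gamma}}$ vertices.
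\end{theorem}

If $\mathrm{NP}\not\subseteq\bigcap_{\eps>0}\mathrm{DTIME}(2^{n^\eps})$, the factor in Theorems \ref{thm-1}(a) and \ref{thm-3} improves to $N^{1/(\log\log N)^{O(1)}}$.

The statement one would most like is NP-hardness with a factor $N^{\Omega(1)}$ for $2$-colorable hypergraphs of uniformity $3$ or $4$. We do not prove it. We also leave open the exponent $1-\gamma$ with two colors at uniformities $4$, $5$ and $6$, and we prove nothing about uniformity $3$.

\subsection{Problem Definition}
Write ${\sf IS}(G)$ for the size of a largest independent set of $G$. We use the gap problem of \cite{KS14a}.

\medskip\noindent
{\sc ISColor}$(k,q,Q)$: Given a $k$-uniform hypergraph $G$ on $N$ vertices, distinguish between
\begin{itemize}
\item YES Case: $G$ is $q$-colorable.
\item NO Case: ${\sf IS}(G)<N/Q$.
\end{itemize}
A NO instance is not $Q$-colorable, so hardness of this problem gives hardness of coloring with $Q$ colors.

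\subsubsection*{Our Results}
Let $Q_\alpha=2^{(\log N)^\alpha}$. We show that {\sc ISColor}$(O(1/\gamma),2,Q_{1-\gamma})$ is NP-hard, and that
\[
\textsc{ISColor}(7,2,Q_{1-\gamma}),\qquad \textsc{ISColor}(4,2,Q_{1/2-\gamma}),\qquad \textsc{ISColor}(4,5,Q_{1-\gamma})
\]
are quasi-NP-hard, the last with almost $2$-colorable YES instances. Each result extends to every larger constant uniformity, by replacing each hyperedge with all its supersets of that size.

\subsection{Previous Work}
A $2$-colorable $4$-uniform hypergraph can be efficiently colored with $\tilde O(N^{3/4})$ colors~\cite{CF}. Super-constant hardness was first shown by Guruswami, H\aa stad and Sudan~\cite{GHS}. Saket~\cite{Saket} obtained a factor $(\log N)^{\Omega(1)}$ for independent sets. For coloring, Bhangale~\cite{Bhangale} showed NP-hardness with $(\log N)^{\Omega(1)}$ colors and quasi-NP-hardness with $\Omega(\log N/\log\log N)$ colors.

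Larger factors came from the low-degree long code~\cite{DG,GHHSV}. Khot and Saket~\cite{KS14b} reached $2^{(\log N)^{\Omega(1)}}$ for $2$-colorable $12$-uniform hypergraphs. Varma~\cite{Varma} extended this to $2$-colorable $8$-uniform and $4$-colorable $4$-uniform hypergraphs, and Huang~\cite{Huang} raised the exponent to $1/10-o(1)$. These are all quasi-NP-hardness results.

The recent proofs of the $d$-to-$1$ Games Conjecture with perfect completeness~\cite{FMW,OAI} make the result of \cite{KS14a} on $2$-colorable $3$-uniform hypergraphs unconditional. That result concerns constant factors. Bhangale, Krishna Priya KM and Rubin-Toles~\cite{BKR} showed that it is quasi-NP-hard to color such hypergraphs with $(\log N)^{\Omega(1)}$ colors.

\subsection{Overview of Techniques}
As in \cite{KS14a}, we combine an Outer Verifier having linear constraints with an Inner Verifier based on folded Hadamard Codes. To rule out independent sets of density $2^{-\Omega(t)}$ with an almost polynomial factor, the labels and the randomness must have about $t$ bits. Our linear constraints are exactly satisfiable in the YES Case. The hardness lies in satisfying them with labels that are \emph{small}.

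\subsubsection*{$2$-Colorable Hypergraphs of Constant Uniformity}
We hash the assignments to a Label Cover instance into $t$ \emph{cells}. A label contains a vector $e\in\F_2^t$, which for an honest label indicates the cell of the assignment. In the NO Case, every solution to a suitable linear relaxation gives $e$ weight at least $t/8$, except with probability $2^{-\Omega(t)}$ over the hash. The Inner Verifier queries two perturbations of a point, supported on disjoint sets of cells. An honest label is unaffected by at least one of them, while labels of large weight contribute little to the Fourier expansion.

The relaxation is that of Arora, Babai, Stern and Sweedyk~\cite{ABSS}, extended by low-degree moments in the spirit of \cite{DG,KS14b,Huang}. We make it locally checkable by low-degree testing~\cite{RS,MR08}. For NP-hardness we follow the recursion of Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS}, keeping every check linear.

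\subsubsection*{$2$-Colorable $4$-Uniform Hypergraphs}
Here each cell has its own Hadamard Code. One pair of queries is forced to disagree on most cells, and takes part in a consistency check only on the few others. The labels decoded from these few cells automatically have small weight. The code has dimension about $t^2$, which accounts for the exponent $1/2$.

\subsubsection*{$5$-Colorable $4$-Uniform Hypergraphs}
We run the four-query test of \cite{KS14a} modulo a prime $p=t^{O(1)}$, and color by five arcs of $\mathbb{Z}_p$. Certain coordinates of an honest label are $\pm1$. We add noise to these which is too small ever to spoil the coloring, but which suppresses labels having many large coordinates.

\medskip\noindent
{\bf Organization of Paper.} Section \ref{sec-prelim} states our Outer Verifiers, whose constructions are given in full in Appendices \ref{app-star} and \ref{app-prime}. Sections \ref{sec-1}, \ref{sec-2} and \ref{sec-3} prove Theorems \ref{thm-1}, \ref{thm-2} and \ref{thm-3}.

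\section{Preliminaries}\label{sec-prelim}
Every reduction is deterministic and starts from a $3$SAT formula of sufficiently large size $n$. The YES and NO Cases refer to its satisfiability. The parameter $t$ is a power of $2$, and logarithms are to base $2$. The exponents hidden in $\plog$ do not depend on $t$.

\subsection{Linear Star Games}
Call $e\in\F_2^t$ \emph{light} if its Hamming weight $\wt(e)$ is odd and less than $t/8$.

\begin{definition}
A \emph{linear star game with $r$ arms} has a set of \emph{blocks}, an $\F_2$-space $Z$, and a finite multiset of \emph{rounds}. Each block $W$ has an $\F_2$-space $Y_W$ of labels and a linear map $e:Y_W\to\F_2^t$. A round specifies a block $W$, questions $U_1,\dots,U_r$, and linear maps $\pi_1,\dots,\pi_r:Y_W\to Z$. The block of a uniformly random round is uniformly distributed.

A \emph{strategy} chooses labels $y_W\in Y_W$ and answers $a_i(U)\in Z$. It \emph{passes} a round if $\pi_i(y_W)=a_i(U_i)$ for all $i$. The game is \emph{perfect} if some strategy, with every $e(y_W)$ a unit vector, passes all rounds. Its \emph{light value} is the maximum over strategies of the probability that a random round is passed and $e(y_W)$ is light.
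\end{definition}
We write $\omega(y)=\sum_j e(y)_j\in\F_2$. The game has \emph{randomness} $R$ if it has at most $2^R$ rounds, and \emph{length} $D$ if $Z$ and all $Y_W$ have dimension at most $D$.

\begin{theorem}\label{thm-star}
In each of the following settings there is a reduction, running in time $2^{O(R)}$, to linear star games which are perfect in the YES Case and have light value $2^{-\Omega(t)}$ in the NO Case.
\begin{enumerate}
\item[(i)] For $\log n\le t\le n$: one arm, $R=t^2\,\plog$ and $D=t\,\plog$.
\item[(ii)] For $\log n\le t\le n$: two arms, and $R,D=t\,\plog$.
\item[(iii)] For constant $\gamma\in(0,1)$ and $t=\Theta((\log n)^{1-\gamma/2})$: $O(1/\gamma)$ arms, and $R,D=O(\log n)$. The constants in $R$, $D$ and the light value depend on $\gamma$.
\end{enumerate}
\end{theorem}

Given a round, its \emph{$i$th partner} $(W_i,\pi_i')$ consists of the block and the $i$th map of a fresh random round, conditioned on having the same $U_i$. Partners are sampled independently.

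\subsection{A Game over a Prime Field}
For $b\in\F_p$ let $|b|$ be the least absolute value of an integer representing $b$. Strategies and partners for the next game are defined as for a star game with one arm.

\begin{theorem}\label{thm-prime}
Let $\log n\le t\le n$. In time $2^{\plog}$ one can construct a prime $20t\le p\le t^{O(1)}$ and a game with rounds $(W,U,\pi)$ as follows. The block $W$ is uniformly distributed. It has an $\F_p$-space $Y_W$ of dimension $\plog$ with two linear forms $b$ and $c$, and $\pi:Y_W\to\F_p$ is linear.
\begin{itemize}
\item \textnormal{{\bf YES} Case.} Some strategy with $c(y_W)=1$ and $b(y_W)=\pm1$ for all $W$ passes every round.
\item \textnormal{{\bf NO} Case.} For every strategy and every $c_0\neq0$, the probability that a round is passed, $c(y_W)=c_0$ and $|b(y_W)|\le40t$ is at most $2^{-18}$.
\end{itemize}
\end{theorem}
It will be used with two known results. A \emph{projection game} is a two-prover game in which the first answer leaves at most one acceptable second answer. Parallel edges are allowed.

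\begin{theorem}[\cite{DS}]\label{thm-DS}
The $r$-fold parallel repetition of a projection game of value at most $\rho\le1$ has value at most $\min\{(4\rho)^{r/4},\,(1-(1-\rho)^2/16)^r\}$.
\end{theorem}

\begin{theorem}[\cite{KP}]\label{thm-KP}
In time $2^{\plog}$ one can construct a system of linear equations over $\F_2$ on $n_1\ge n$ variables, with three variables in each equation, whose maximum satisfiable fraction is at least $1-2^{-\Omega(\sqrt{\log n_1})}$ in the YES Case and at most $1-\Omega(\log^{-3}n_1)$ in the NO Case.
\end{theorem}

\subsection{Weights and Fourier Analysis}
In our reductions each block owns a set of vertices. All blocks have equal weight, spread uniformly over their vertices, and the total weight is $1$. Hyperedges are given as $k$-tuples, possibly with repeated entries.

To obtain an unweighted $k$-uniform hypergraph, let $L$ be $2^t$ times the least common multiple of the block sizes. Replace each vertex of a block of size $m$ by $L/m$ copies. The hyperedges are the $k$-sets containing a copy of each entry of some tuple. A coloring with no monochromatic tuple lifts to a proper coloring, and this remains so after deleting blocks. An independent set with at least $k$ vertices projects to a set which contains no tuple and whose weight is at least its relative size. Our block sizes have the form $2^ip^j$, so $L$ is polynomial in $2^t$ and the largest block size. It therefore suffices to analyze the weighted instances.

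For an $\F_2$-space $Y$ with dual $Y^*$, and $F:Y^*\to\mathbb{R}$, put $\wh F(y)=\E_f[F(f)(-1)^{f(y)}]$ for $y\in Y$. Then for $v\in Y^*$,
\begin{equation}\label{eq-planch}
\E_f[F(f)G(f+v)]=\sum_y\wh F(y)\wh G(y)(-1)^{v(y)}.
\end{equation}
We also need the following case of reverse hypercontractivity.
\begin{lemma}[\cite{MORSS}]\label{lem-RH}
Let $A\subseteq\F_2^t$ have density $\delta$. If $x$ is uniform and $x'$ is obtained by flipping each bit of $x$ independently with probability $15/16$, then $\Pr[x,x'\in A]\ge\delta^{16}$.
\end{lemma}
This is the bound $\delta^{2/(1-\rho)}$ for two sets of density $\delta$, applied with correlation $\rho=7/8$ to $A$ and its antipode.

\section{Independent Set in $2$-Colorable Hypergraphs of Constant Uniformity}\label{sec-1}

\subsection{Hardness Reduction}
Start with a linear star game with $r$ arms. We construct a $(2r+3)$-uniform hypergraph. We identify $\eta\in\F_2^t$ with the linear form $y\mapsto\eta\cdot e(y)$ on $Y_W$.

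\medskip\noindent
{\bf Vertices.} The pairs $(W,f)$ with $f\in Y_W^*$.

\medskip\noindent
{\bf Hyperedges.} Choose a round and its $r$ partners. Choose $f\in Y_W^*$, $g_i\in Y_{W_i}^*$ and $z_i\in Z^*$ uniformly. Choose a uniform set $S\subseteq[t]$, and uniform vectors $\eta,\eta'\in\F_2^t$ supported in $S$ and in its complement $\bar S$ respectively. Every such choice gives a hyperedge on
\[
(W,f+\eta),\quad (W,f+\eta'),\quad \Big(W,f+\omega+\sum_i z_i\pi_i\Big),
\]
together with $(W_i,g_i)$ and $(W_i,g_i+z_i\pi_i')$ for $i=1,\dots,r$.

\subsection{YES Case}
Take a strategy witnessing that the game is perfect, and color $(W,f)$ by $f(y_W)$. If $z_i(a_i(U_i))=1$ for some $i$, the two vertices of the $i$th partner have different colors. Otherwise the third vertex has color $f(y_W)+1$. Since $e(y_W)$ is a unit vector and $\eta,\eta'$ have disjoint supports, one of the first two vertices has color $f(y_W)$. So no hyperedge is monochromatic.

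\subsection{NO Case}
Let $s$ be the light value. Consider an independent set of weight $\delta>0$, with indicator $A_W$ on the block $W$. For $a\in Z$ define
\begin{equation}\label{eq-mu}
\mu_{i,U}(a)=\E\Big[\sum_{y:\,\pi_i(y)=a}\wh A_W(y)^2\ \Big|\ U_i=U\Big].
\end{equation}
These numbers are nonnegative and their sum over $a$ is at most $1$. Put $P=\prod_iA_{W_i}(g_i)A_{W_i}(g_i+z_i\pi_i')$. By \eqref{eq-planch}, given the round and $z_i$, the $i$th factor of $P$ has mean $\sum_a\mu_{i,U_i}(a)(-1)^{z_i(a)}$. Averaging over the $z_i$ gives, for any functions $F_W,G_W$ and $c\in\F_2$,
\begin{equation}\label{eq-main}
\E\Big[F_W(f)\,G_W\Big(f+c\omega+\sum_iz_i\pi_i\Big)P\Big]
=\E\sum_y\wh F_W(y)\wh G_W(y)(-1)^{c\omega(y)}\prod_i\mu_{i,U_i}(\pi_iy).
\end{equation}
Let $H_W(f)=\E_{S,\eta,\eta'}[A_W(f+\eta)A_W(f+\eta')]$, and let $\Theta_c$ be the value of \eqref{eq-main} for $F=H$ and $G=A$. Independence says that $\Theta_1=0$.

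\begin{lemma}\label{lem-lower}
$\Theta_0\ge\Omega_r(\delta^{2r+4})$.
\end{lemma}
\begin{proof}
Let $A_W^S(f)$ be the average of $A_W(f+\eta)$ over $\eta$ supported in $S$. Then $H_W=\E_S[A_W^SA_W^{\bar S}]$. As $A_W^S$ is the density of the independent set in a coset,
\[
\Pr_{W,f,S}\big[A_W(f)=1\text{ and }\min\{A_W^S(f),A_W^{\bar S}(f)\}<\delta/8\big]\le\delta/4 .
\]
Discard from the independent set the vertices for which this event holds for more than half of the sets $S$. What remains has weight at least $\delta/2$, and its indicator $B_W$ satisfies $H_W\ge(\delta^2/128)B_W$.

Put $\rho=\wh B_W(0)^2$ and $\theta=\E[\rho]\ge\delta^2/4$. Note that $\mu_{i,U_i}(0)\ge\E[\rho\mid U_i]$. With $F=G=B$ and $c=0$, all terms of \eqref{eq-main} are nonnegative. Keeping only $y=0$ gives
\[
\Theta_0\ge\frac{\delta^2}{128}\,\E\Big[\rho\prod_i\E[\rho\mid U_i]\Big].
\]
For each $i$, the rounds with $\E[\rho\mid U_i]<\theta/(2r)$ contribute at most $\theta/(2r)$ to $\E[\rho]$. So the last expectation is at least $(\theta/2)(\theta/(2r))^r$.
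\end{proof}

\begin{lemma}\label{lem-decay}
For every $W$, $\sum_{y:\,\wt(e(y))\ge t/8}\wh H_W(y)^2\le2^{-t/8}$.
\end{lemma}
\begin{proof}
The vector $d=\eta+\eta'$ is uniform and independent of $S$. Given $d$, the vector $\eta$ is uniform among those supported within the support of $d$. With $A_d(f)=A_W(f)A_W(f+d)$ we have $H_W(f)=\E_{d,\eta}[A_d(f+\eta)]$, and hence
\[
\wh H_W(y)=\E_d\big[\wh A_d(y)\cdot\mathbf 1\{d\text{ and }e(y)\text{ have disjoint supports}\}\big].
\]
By Cauchy--Schwarz, $\wh H_W(y)^2\le2^{-\wt(e(y))}\E_d[\wh A_d(y)^2]$. Now sum over $y$ and use Parseval's identity.
\end{proof}

By \eqref{eq-main},
\[
\Theta_0=\Theta_0-\Theta_1\le2\,\E\sum_{y:\,\omega(y)=1}|\wh H_W(y)\wh A_W(y)|\prod_i\mu_{i,U_i}(\pi_iy).
\]
In this expectation the labels with $\wt(e(y))\ge t/8$ contribute at most $2^{-t/16}$, by Lemma \ref{lem-decay} and Cauchy--Schwarz. For the other labels $e(y)$ is light. Since $\sum_y|\wh H_W(y)\wh A_W(y)|\le1$, we may independently choose $y_W=y$ with probability at least $|\wh H_W(y)\wh A_W(y)|$, and $a_i(U)=a$ with probability at least $\mu_{i,U}(a)$. This random strategy shows that those labels contribute at most $s$. Therefore
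\[
\delta^{2r+4}\le O_r(s+2^{-t/16}),
\]
and $\delta\le2^{-\Omega(t)}$.

\medskip\noindent
{\bf Setting the Parameters.} The reduction has size and running time $2^{O(R+D+t)}$. For part (a) of Theorem \ref{thm-1}, use Theorem \ref{thm-star}(ii). The uniformity is $7$ and $t\le\log N\le t(\log n)^C$ for an absolute constant $C$. Taking $t=\Theta((\log n)^\ell)$ for a large constant $\ell$ gives $\delta<2^{-(\log N)^{1-\gamma}}$. Taking $t=\Theta(n^\eps)$ instead gives $\delta<N^{-1/(\log\log N)^{C+1}}$ in time at most $2^{n^{2\eps}}$.

For part (b), use Theorem \ref{thm-star}(iii). The uniformity is $O(1/\gamma)$, the running time is polynomial, and $\delta\le2^{-\Omega((\log N)^{1-\gamma/2})}<2^{-(\log N)^{1-\gamma}}$.

\section{Independent Set in $2$-Colorable $4$-Uniform Hypergraphs}\label{sec-2}

\subsection{Hardness Reduction}
Start with the game of Theorem \ref{thm-star}(i), with rounds $(W,U,\pi)$. Let $Y_{W,j}$ be the subspace of those $y\in Y_W$ for which $e(y)$ vanishes outside coordinate $j$. Let $\mathbf Y_W=Y_{W,1}\times\dots\times Y_{W,t}$. For $\alpha\in\mathbf Y_W$ and $S\subseteq[t]$ put
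\[
\alpha_S=\sum_{j\in S}\alpha_j\in Y_W,\qquad \omega_S(\alpha)=\omega(\alpha_S),\qquad\pi_S(\alpha)=\pi(\alpha_S).
\]

\noindent
{\bf Vertices.} The pairs $(W,f)$ with $f\in\mathbf Y_W^*$.

\medskip\noindent
{\bf Hyperedges.} Choose a round and its partner $(W',\pi')$. Choose $f\in\mathbf Y_W^*$, $g\in\mathbf Y_{W'}^*$ and $z\in Z^*$ uniformly. Put each $j\in[t]$ into $S$ independently with probability $1/16$. Every such choice gives a hyperedge on
\[
(W,f+\omega_{\bar S}),\quad(W,f+\omega_S+z\pi_S),\quad(W',g),\quad(W',g+z\pi'_{[t]}).
\]

\subsection{YES Case}
Take a strategy witnessing that the game is perfect. If $e(y_W)$ is the $j$th unit vector, let $\alpha^W\in\mathbf Y_W$ have $y_W$ in position $j$ and zero elsewhere. Color $(W,f)$ by $f(\alpha^W)$. If $z(a(U))=1$, the last two vertices have different colors. Otherwise $z\pi_S(\alpha^W)=0$, and the colors of the first two vertices differ by $\omega(y_W)=1$.

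\subsection{NO Case}
Let $s$ be the light value. Let $A_W$ be the indicators of an independent set of weight $\delta$, and put $\delta_W=\wh A_W(0)$. Define $\mu_U$ as in \eqref{eq-mu}, using the map $\pi_{[t]}$ on $\mathbf Y_W$. The computation that gave \eqref{eq-main} now gives, for $c\in\F_2$,
\begin{align*}
\Theta_c&:=\E\big[A_W(f+\omega_{\bar S})\,A_W(f+c\omega_S+z\pi_S)\,A_{W'}(g)\,A_{W'}(g+z\pi'_{[t]})\big]\\
&\phantom{:}=\E\sum_\alpha\wh A_W(\alpha)^2(-1)^{\omega_{\bar S}(\alpha)+c\omega_S(\alpha)}\mu_U(\pi(\alpha_S)).
\end{align*}
Independence says that $\Theta_1=0$, so
\[
\Theta_0=\Theta_0-\Theta_1\le2\,\E\sum_{\alpha:\,\omega(\alpha_S)=1}\wh A_W(\alpha)^2\mu_U(\pi(\alpha_S)).
\]
Fix $S$ with $|S|<t/8$. The vector $e(\alpha_S)$ is supported in $S$, so it is light whenever $\omega(\alpha_S)=1$. Choose $\alpha$ with probability at least $\wh A_W(\alpha)^2$ and set $y_W=\alpha_S$. Independently choose $a(U)$ according to $\mu_U$. This strategy shows that the expectation above, conditioned on $S$, is at most $s$. By Hoeffding's inequality $\Pr[|S|\ge t/8]\le e^{-t/128}$. Hence $\Theta_0\le2(s+e^{-t/128})$.

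For a lower bound, put $B_{W,S}(f)=A_W(f)A_W(f+\omega_{\bar S})$. The first two factors in $\Theta_0$ are at least $B_{W,S}(f)$ and $B_{W,S}(f+z\pi_S)$. Thus
\[
\Theta_0\ge\E\sum_\alpha\wh B_{W,S}(\alpha)^2\mu_U(\pi(\alpha_S))\ge\E\big[\wh B_{W,S}(0)^2\mu_U(0)\big].
\]
For each $f_0$, apply Lemma \ref{lem-RH} to the family $\{J\subseteq[t]:A_W(f_0+\omega_J)=1\}$. Averaging over $f_0$ and using convexity gives $\E_S[\wh B_{W,S}(0)]\ge\delta_W^{16}$. Also $\mu_U(0)\ge\E[\delta_W^2\mid U]\ge\E[\delta_W^{32}\mid U]$. Since $S$ is independent of the round,
\[
\Theta_0\ge\E\big[\E[\delta_W^{32}\mid U]^2\big]\ge\delta^{64}.
\]
We conclude that $\delta\le2^{-\Omega(t)}$.

\medskip\noindent
{\bf Setting the Parameters.} The size and running time are $2^{O(R+tD)}=2^{t^2\plog}$. With $t=\Theta((\log n)^\ell)$ for a large constant $\ell$ we get $\delta<2^{-(\log N)^{1/2-\gamma}}$. This proves Theorem \ref{thm-2}.

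\section{Independent Set in $5$-Colorable $4$-Uniform Hypergraphs}\label{sec-3}

\subsection{Hardness Reduction}
\subsubsection{Outer Verifier}
A round consists of two independent parts.

The first part is $t$ independent rounds $(W_i,U_i,\pi_i)$ of the game of Theorem \ref{thm-prime}. Its label space $Y$ consists of the tuples $y\in\prod_iY_{W_i}$ for which all $c(y_i)$ are equal. We call their common value $c(y)$, and put $b_i(y)=b(y_i)$ and $\pi(y)=(\pi_i(y_i))_i\in\F_p^t$.

The second part is the Outer Verifier of \cite{KS14a}, and serves only to provide almost $2$-colorability. Choose $r$ random equations from Theorem \ref{thm-KP}, with right hand sides $d_1,\dots,d_r$, and a random variable from each. The label space is
\[
Y'=\{(x,\omega)\in\F_2^{r\times3}\times\F_2:\ x_{i1}+x_{i2}+x_{i3}=\omega d_i\text{ for all }i\},
\]
and $\pi':Y'\to\F_2^r$ reads the chosen variables. Labels with $\omega=1$ are satisfying assignments to the equations. By Theorem \ref{thm-DS} we can fix $r=t\,\plog$ so that, in the NO Case, this repeated equation versus variable game has value at most $2^{-t}$.

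The block $\mathbf W$ of the round consists of the $W_i$ and the $r$ equations. The question $\mathbf U$ consists of the $U_i$ and the $r$ variables.

\subsubsection{Inner Verifier}
{\bf Vertices.} The triples $(\mathbf W,f,f')$, where $f$ is an $\F_p$-linear form on $Y$ and $f'$ is an $\F_2$-linear form on $Y'$.

\medskip\noindent
{\bf Hyperedges.} Let $H=\lfloor p/(20t)\rfloor\ge p/(40t)$. Choose a round and its partner $(\tilde{\mathbf W},\tilde\pi,\tilde\pi')$. Choose vertices $(\mathbf W,f,f')$ and $(\tilde{\mathbf W},g,g')$, vectors $z\in\F_p^t$ and $z'\in\F_2^r$, and integers $\eta_i,\eta_i'\in\{0,\dots,H-1\}$, all uniformly. The hyperedge consists of these two vertices and
\[
\Big(\mathbf W,\ f+z\cdot\pi+\tfrac{p-1}2\,c+\sum_{i=1}^t(\eta_i-\eta_i')b_i,\ f'+z'\cdot\pi'+\omega\Big),\qquad
(\tilde{\mathbf W},\ g+z\cdot\tilde\pi,\ g'+z'\cdot\tilde\pi').
\]

\subsection{YES Case}
Let $y\in Y$ consist of the labels given by Theorem \ref{thm-prime}. View $f(y)$ in $\{0,\dots,p-1\}$ and color $(\mathbf W,f,f')$ by $\lfloor5f(y)/p\rfloor$. In a hyperedge, take the difference of the two values in $\mathbf W$ and subtract the difference of the two values in $\tilde{\mathbf W}$. The terms in $z$ cancel, leaving $v=\frac{p-1}2+\sum_i\pm(\eta_i-\eta_i')$. Thus $|v|\ge\frac{p-1}2-\frac p{20}>\frac{2p}5$. In a monochromatic hyperedge both differences would be less than $p/5$ in absolute value. So the coloring is proper.

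Next fix a best assignment to the linear system, and delete the blocks containing a violated equation. Their weight is at most $r2^{-\Omega(\sqrt{\log n})}$. In each remaining block the assignment gives a label $y'\in Y'$ with $\omega=1$. Color by $f'(y')$. The four colors of any remaining hyperedge sum to $1$, so this is a proper $2$-coloring.

\subsection{NO Case}
Let $A_{\mathbf W}$ be the indicators of an independent set of weight $\delta$. Expand them in the characters $(f,f')\mapsto\phi^{f(y)}(-1)^{f'(y')}$, where $\phi=\exp(2\pi\sqrt{-1}/p)$. Define $\mu_{\mathbf U}$ on $\F_p^t\times\F_2^r$ as in \eqref{eq-mu}, with $|\wh A_{\mathbf W}|^2$ in place of the squares. It is invariant under negation, because $A_{\mathbf W}$ is real. Put $\Lambda(b)=|\E_{0\le\eta<H}[\phi^{\eta b}]|^2$. Averaging over the choices in a hyperedge gives
\[
0=\E\sum_{y,y'}|\wh A_{\mathbf W}(y,y')|^2\ \phi^{\frac{p-1}2c(y)}(-1)^{\omega(y')}\ \mu_{\mathbf U}(\pi y,\pi'y')\prod_{i=1}^t\Lambda(b_i(y)).
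\]
The terms with $c(y)=0$ and $\omega(y')=0$ are nonnegative. The term $(y,y')=(0,0)$ alone contributes at least $\E[\E[\wh A_{\mathbf W}(0,0)^2\mid\mathbf U]^2]\ge\delta^4$.

We bound the other terms in absolute value, viewing $|\wh A_{\mathbf W}|^2$ and $\mu_{\mathbf U}$ as a random strategy.
\begin{itemize}
\item The terms with $\omega(y')=1$ contribute at most $2^{-t}$, by the choice of $r$.
\item Summing a geometric series gives $\Lambda(b)\le(p/(2H|b|))^2\le1/4$ when $|b|>40t$. So the terms with $|b_i(y)|>40t$ for at least $t/2$ indices contribute at most $2^{-t}$.
\item For each remaining term there are $c_0\ne0$ and a set $I$ of $t/2$ indices with $c(y_i)=c_0$ and $|b(y_i)|\le40t$ for all $i\in I$. Fix $c_0$, $I$, and all the randomness outside the rounds indexed by $I$. Theorems \ref{thm-prime} and \ref{thm-DS} bound the contribution by $(4\cdot2^{-18})^{t/8}=2^{-2t}$. The total over $c_0$ and $I$ is at most $(p-1)2^{-t}$.
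\end{itemize}
Hence $\delta^4\le(p+1)2^{-t}$, and $\delta\le2^{-\Omega(t)}$.

\medskip\noindent
{\bf Setting the Parameters.} The size and running time are $2^{t\,\plog}$, so both choices of $t$ made for Theorem \ref{thm-1}(a) apply. For $t=\Theta((\log n)^\ell)$ the deleted fraction $r2^{-\Omega(\sqrt{\log n})}$ is at most $2^{-(\log N)^\xi}$ for a constant $\xi>0$ depending on $\ell$. This proves Theorem \ref{thm-3}.

\begin{thebibliography}{99}\small
\bibitem{ABSSW} P. Amireddy, A. R. Behera, S. Srinivasan, M. Sudan and S. V. Willumsgaard. Ideals, Macaulay bases, and PCPs. Preprint, 2025.
\bibitem{ABSS} S. Arora, L. Babai, J. Stern and Z. Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. \emph{JCSS}, 1997.
\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{JACM}, 1998.
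\bibitem{AS} S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{JACM}, 1998.
\bibitem{BS} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity. \emph{SIAM J. Comput.}, 2008.
\bibitem{Bhangale} A. Bhangale. NP-hardness of coloring 2-colorable hypergraph with poly-logarithmically many colors. \emph{ICALP}, 2018.
\bibitem{BKR} A. Bhangale, Krishna Priya KM and S. Rubin-Toles. Hardness of coloring 2-colorable 3-uniform hypergraphs with $\log^{\Omega(1)}n$ colors. arXiv:2610.37869, 2026.
\bibitem{CF} H. Chen and A. Frieze. Coloring bipartite hypergraphs. \emph{IPCO}, 1996.
\bibitem{DFKRS} I. Dinur, E. Fischer, G. Kindler, R. Raz and S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. \emph{Computational Complexity}, 2011.
\bibitem{DG} I. Dinur and V. Guruswami. PCPs via low-degree long code and hardness for constrained hypergraph coloring. \emph{FOCS}, 2013.
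\bibitem{DS} I. Dinur and D. Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014. arXiv:1305.1979.
\bibitem{FMW} Y. Fei, D. Minzer and S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378, 2026.
\bibitem{GHHSV} V. Guruswami, P. Harsha, J. H\aa stad, S. Srinivasan and G. Varma. Super-polylogarithmic hypergraph coloring hardness via low-degree long codes. \emph{STOC}, 2014.
\bibitem{GHS} V. Guruswami, J. H\aa stad and M. Sudan. Hardness of approximate hypergraph coloring. \emph{SIAM J. Comput.}, 2002.
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. AMS}, 2006.
\bibitem{Huang} S. Huang. $2^{(\log N)^{1/10-o(1)}}$ hardness for hypergraph coloring. arXiv:1504.03923, 2015.
\bibitem{KP} S. Khot and A. K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. \emph{ICALP}, 2006.
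\bibitem{KS14a} S. Khot and R. Saket. Hardness of finding independent sets in 2-colorable and almost 2-colorable hypergraphs. \emph{SODA}, 2014. arXiv:1308.3247.
\bibitem{KS14b} S. Khot and R. Saket. Hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. \emph{FOCS}, 2014.
\bibitem{MR08} D. Moshkovitz and R. Raz. Sub-constant error low degree test of almost-linear size. \emph{SIAM J. Comput.}, 2008.
\bibitem{MR10} D. Moshkovitz and R. Raz. Two-query PCP with subconstant error. \emph{JACM}, 2010.
\bibitem{MORSS} E. Mossel, R. O'Donnell, O. Regev, J. Steif and B. Sudakov. Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality. \emph{Israel J. Math.}, 2006.
\bibitem{NN} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
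\bibitem{Nisan} N. Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 1992.
\bibitem{OAI} OpenAI. Perfect completeness for 2-to-1 games. Preprint, github.com/openai/math, 2026.
\bibitem{Raz} R. Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 1998.
\bibitem{RS} R. Raz and S. Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. \emph{STOC}, 1997.
\bibitem{Saket} R. Saket. Hardness of finding independent sets in 2-colorable hypergraphs and of satisfiable CSPs. \emph{CCC}, 2014.
\bibitem{Varma} G. Varma. Reducing uniformity in Khot--Saket hypergraph coloring hardness reductions. \emph{Chicago J. Theor. Comput. Sci.}, 2015.
\end{thebibliography}

\appendix
\section{Construction of the Linear Star Games}\label{app-star}

\subsection{A Linear Relaxation of Label Cover}
A Label Cover instance is a bipartite multigraph with an alphabet $\Sigma$. Each edge $(v,u)$ carries a map $\pi_{vu}:\Sigma\to\Sigma$, and is satisfied if the label of its left endpoint $v$ maps to the label of $u$. We use two known reductions to instances of value $1$ in the YES Case and at most $1/K^2$ in the NO Case.
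\begin{itemize}
\item[(LC1)] For any $K\ge2$: time $n^{O(\log K)}$ and $|\Sigma|=K^{O(1)}$~\cite{AS,ALMSS,Raz}.
\item[(LC2)] For $K\le(\log n)^3$: polynomial time and $\log|\Sigma|=O(\sqrt{\log n})$.
\end{itemize}
For (LC2), Moshkovitz and Raz~\cite{MR10} give soundness $\eps$ with size $n^{1+o(1)}\mathrm{poly}(1/\eps)$ and $\log|\Sigma|=\mathrm{poly}(1/\eps)$. Take $\eps=(\log n)^{-c}$ for a small constant $c$, and apply Theorem \ref{thm-DS} with constantly many repetitions.

A \emph{linear solution} over a field $\F$ consists of a scalar $\omega$ and a vector $\alpha_v\in\F^\Sigma$ for each vertex, such that $\sum_a\alpha_v(a)=\omega$ for every vertex, and $\alpha_u(a')=\sum_{a:\,\pi_{vu}(a)=a'}\alpha_v(a)$ for every edge and every $a'$. A satisfying labeling gives a linear solution with $\omega=1$ in which each $\alpha_v$ is a unit vector.

\begin{lemma}[cf.~\cite{ABSS}]\label{lem-lists}
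In the NO Case, for any linear solution with $\omega\ne0$, at most a $1/K$ fraction of the edges $(v,u)$ have $|\mathrm{supp}(\alpha_v)|<K$.
\end{lemma}
\begin{proof}
All supports are nonempty. Label each vertex by a random element of its support. For an edge $(v,u)$, each element of $\mathrm{supp}(\alpha_u)$ has a preimage in $\mathrm{supp}(\alpha_v)$. So the edge is satisfied with probability at least $1/|\mathrm{supp}(\alpha_v)|$. Compare with the bound $1/K^2$ on the value.
\end{proof}

\subsection{Hashing into Cells}
Put $\kappa=\log t$, and index the coordinates of $\F_2^t$ by $b\in\{0,1\}^\kappa$.

\begin{proposition}\label{prop-cells}
One can construct a set $\mc S$ of seeds and matrices $e_s\in\F_2^{t\times m}$, $s\in\mc S$, as follows.
\begin{itemize}
\item \textnormal{{\bf YES} Case.} For some $x\in\F_2^m$, $e_sx$ is a unit vector for every $s$.
\item \textnormal{{\bf NO} Case.} For every finite field $\F\supseteq\F_2$ and $x\in\F^m$, the probability over $s$ that $e_sx$ is a light vector of $\F_2^t$ is at most $2^{-t/16}$.
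\end{itemize}
The running time is polynomial in $n$ and the following bounds on $m$ and $|\mc S|$.
\begin{enumerate}
\item[(a)] For $\log n\le t\le n$: $m\le2^{\plog}$ and $\mc S=\{0,1\}^\sigma$ with $\sigma=t\,\plog$. Moreover, the entries of $e_s$ are polynomials in $s$ over $\F_2$ of degree $\plog$.
\item[(b)] For $t=\Theta((\log n)^{1-\gamma/2})$: $m,|\mc S|\le n^{O(1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $K=t^3$. We first define a random \emph{view} $V$, which is a set of left vertices. For (a), use (LC1) and let $V$ be the set of all left vertices. For (b), use (LC2), take a random walk of length $O(t)$ in a constant degree expander whose nodes are the Label Cover edges, and let $V$ be the set of their left endpoints. Such a walk meets any given set of at least half the nodes except with probability $2^{-t}$~\cite{HLW}.

Let $\mathbf 1_{v,a}:\Sigma^V\to\F_2$ indicate that $v$ has label $a$. Let $\mc R_d=\mc R_d(V)$ be the span of the products of at most $d$ such functions. An explicit basis consists of the products over distinct vertices that avoid one fixed label. Consider the $\F_2$-space of linear solutions together with, for each possible view, a linear functional $E_V:\mc R_{2\kappa}\to\F_2$ satisfying $E_V[\mathbf 1_{v,a}]=\alpha_v(a)$. Note that $E_V[1]=\omega$. Identify this space with $\F_2^m$ by Gaussian elimination.

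A distribution on an $\F_2$-space is \emph{$\eps$-biased} if each nontrivial character has mean at most $\eps$ in absolute value. In dimension $d$, such a distribution can be efficiently sampled with $O(\log(d/\eps))$ bits~\cite{NN}. The seed chooses $V$ and independent $2^{-t}$-biased elements $\ell_1,\dots,\ell_{\kappa-1}\in\mc R_1$ and $\ell_\kappa\in\mc R_\kappa$. For a bit string $b$ of length $i\le\kappa$, let
\[
C_b=\prod_{j\le i}(1+b_j+\ell_j),\qquad\text{and for $i=\kappa$ define}\quad(e_sx)_b=E_V[C_b].
\]
For each $i$ the functions $C_b$ are the indicators of a partition of $\Sigma^V$. So the coordinates of $e_sx$ sum to $\omega$. In the YES Case, let each $E_V$ be evaluation at a satisfying labeling.

\medskip\noindent
{\bf The NO Case.} Apply to $x$, coordinatewise, an $\F_2$-linear map $\F\to\F_2$ that fixes $1$. This does not change $e_sx$ when $e_sx\in\F_2^t$. So we may assume that $x\in\F_2^m$, and also that $\omega=1$, since light vectors have odd weight. By Lemma \ref{lem-lists}, except with probability $2^{-t}$ the view contains a vertex $v$ with $|\mathrm{supp}(\alpha_v)|\ge t^3$. Fix $V$ and $v$, and abbreviate $E=E_V$ and $\mathbf 1_a=\mathbf 1_{v,a}$.

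We use the following fact. The values of $t/2$ linearly independent functionals at a $2^{-t}$-biased point are within statistical distance $2^{-t/2}$ of uniform, by Parseval's identity. So by Hoeffding's inequality both $0$ and $1$ occur at least $t/8$ times among them, except with probability $\theta=2e^{-t/16}+2^{-t/2}$.

For $i=0,\dots,\kappa-1$ and each $b\in\{0,1\}^i$ we find a set $L_b$ of $(t/2)4^{\kappa-1-i}$ labels $a$ with $E[\mathbf 1_aC_b]=1$. For $i=0$ take a subset of $\mathrm{supp}(\alpha_v)$. Given $\ell_1,\dots,\ell_i$ and $L_b$, consider the functionals $\lambda_a(\ell)=E[\mathbf 1_aC_b\ell]$ on $\mc R_1$, for $a\in L_b$. They are linearly independent, since $\lambda_a(\mathbf 1_{a'})$ is $1$ if $a=a'$ and $0$ otherwise. For a bit $c$, we have $E[\mathbf 1_aC_{bc}]=1$ exactly when $\lambda_a(\ell_{i+1})=c$. Split $L_b$ into groups of size $t/2$ and apply the fact to each. Unless one application fails, we obtain $L_{b0}$ and $L_{b1}$ of size $|L_b|/4$.

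Finally, pick $a(b)\in L_b$ for each of the $t/2$ strings $b$ of length $\kappa-1$. The functionals $\ell\mapsto E[C_b\ell]$ on $\mc R_\kappa$ are linearly independent, as one sees by evaluating them at the elements $\mathbf 1_{a(b')}C_{b'}$. Since $C_{b1}=C_b\ell_\kappa$, one more application of the fact gives $\wt(e_sx)\ge t/8$. The fact was used at most $t^2$ times, and $2^{-t}+t^2\theta\le2^{-t/16}$.

\medskip\noindent
{\bf Parameters.} In (a), $\log m=O(\log n\log^2t)$. Sample each $\ell_j$ as a sum of $t$ independent $\frac12$-biased elements, which makes it $2^{-t}$-biased. Each summand is a function of $\plog$ seed bits, and so is a polynomial of degree $\plog$ in them. As $C_b$ is a product of $\kappa$ factors, the entries of $e_s$ have degree $\plog$.

In (b) there are $n^{O(1)}$ views, and $\log\dim\mc R_{2\kappa}=O(\kappa\sqrt{\log n})$. Sampling the $\ell_j$ directly takes $O(\kappa t+\kappa^2\sqrt{\log n})=O(\log n)$ bits.
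\end{proof}

\subsection{Two Lemmas on Polynomials}
The first lemma reads a linear function of $x$ from three values of a polynomial. It certifies membership in an ideal by quotient polynomials, as in \cite{BS}, and bundles these using extra variables, as in \cite{ABSSW}.

Let $\F$ be any finite field, and let $m\le h^\mu$ with $h,\mu\ge2$. Index the coordinates of $\F^m$ by distinct $a\in\{0,\dots,h-1\}^\mu$, and put $\bar a_i=h-1-a_i$. In the variables $\zeta=(\zeta_1,\dots,\zeta_{2\mu})$ write $\zeta^*=\prod_i\zeta_i^{h-1}$ and $\zeta^h=(\zeta_i^h)_i$. Let $\lambda(u)$ be a vector of $m$ polynomials of degree at most $d_0$ in further variables $u$. For a polynomial $\Pi(u,\zeta,w)$, where $w=(w_1,\dots,w_{2\mu})$, define
\[
\Dec_\Pi(u,\zeta)=\Big(\sum_a\lambda_a(u)\zeta^{(\bar a,a)}\Big)\Pi(0,\zeta,0)-\Pi(u,\zeta,\zeta^h)+\Pi(u,\zeta,0).
\]
Let $x(\Pi)\in\F^m$ list the coefficients of the monomials $\zeta^{(a,\bar a)}$ in $\Pi(0,\zeta,0)$.

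\begin{lemma}\label{lem-dec}
For every $\Pi$, the coefficient of $\zeta^*$ in $\Dec_\Pi$ is $\langle\lambda(u),x(\Pi)\rangle$. For every $x\in\F^m$ there is $\Pi$ of degree at most $d_0+2\mu h$ with $\Pi(0,\zeta,0)=\sum_ax_a\zeta^{(a,\bar a)}$ and $\Dec_\Pi=\langle\lambda(u),x\rangle\zeta^*$.
\end{lemma}
\begin{proof}
Each monomial of $\Pi(u,\zeta,\zeta^h)-\Pi(u,\zeta,0)$ is divisible by some $\zeta_i^h$. This gives the first claim. For the second, put $X=\sum_ax_a\zeta^{(a,\bar a)}$. If $a\ne a'$, then $\zeta^{(\bar a,a)}\zeta^{(a',\bar a')}$ is divisible by some $\zeta_i^h$. Hence
\[
\Big(\sum_a\lambda_a(u)\zeta^{(\bar a,a)}\Big)X=\langle\lambda(u),x\rangle\zeta^*+\sum_i\zeta_i^hG_i(u,\zeta)
\]
with $\deg G_i<d_0+2\mu h$. Take $\Pi=X+\sum_iw_iG_i$.
\end{proof}

The second lemma is a standard consequence of the plane versus point test.

\begin{theorem}[\cite{RS,MR08}]\label{thm-LDT}
There is an absolute constant $C$ such that the following holds for $M\ge3$, $\Delta\ge1$, $\eps\in(0,1)$ and $|\F|\ge(M\Delta/\eps)^C$. Let $T:\F^M\to\F$, and assign to each affine plane a polynomial on it of degree at most $\Delta$. If the polynomial of a random plane agrees with $T$ at a random point of the plane with probability $\rho$, then some polynomial on $\F^M$ of degree at most $\Delta$ agrees with $T$ on at least a $\rho-\eps$ fraction of the points.
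\end{theorem}

Let $\mc L(T)$ be the set of polynomials of degree at most $\Delta$ that agree with $T$ on at least an $\eps$ fraction of $\F^M$. For a curve $g:\F\to\F^M$ of degree at most $Q$ and $v=(v_1,v_2,v_3)\in(\F^M)^3$, define $\Gamma_v:\F^4\to\F^M$ by
\[
\Gamma_v(\tau)=g(\tau_0)+\tau_1v_1+\tau_2v_2+\tau_3v_3.
\]

\begin{lemma}\label{lem-listdec}
Let $M\ge3$ and $|\F|\ge(QM\Delta/\eps)^{C'}$ for a large absolute constant $C'$. Then $|\mc L(T)|\le2/\eps$. Moreover, for any polynomials $\Phi_v$ on $\F^4$ of degree at most $\Delta$,
\[
\Pr_{v,\tau}\big[\Phi_v(\tau)=T(\Gamma_v(\tau))\text{ and }\Phi_v\ne\Pi\circ\Gamma_v\text{ for all }\Pi\in\mc L(T)\big]\le2\eps.
\]
\end{lemma}
\begin{proof}
By inclusion-exclusion and the Schwartz--Zippel lemma, the agreement sets of $L$ members of $\mc L(T)$ cover at least an $L\eps-L^2\Delta/|\F|$ fraction of $\F^M$. For $L=\lfloor2/\eps\rfloor+1$ this exceeds $1$, which proves the first claim.

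Call a point \emph{explained} if $T$ agrees there with a member of $\mc L(T)$. If the event in the lemma occurs and $\Gamma_v(\tau)$ is explained, then $\Phi_v$ agrees at $\tau$ with one of at most $2/\eps$ other polynomials of degree at most $Q\Delta$. This has probability at most $2Q\Delta/(\eps|\F|)$.

Let $T'(u)=u_1^{\Delta+1}$ at explained points and $T'(u)=T(u)$ elsewhere. No polynomial of degree at most $\Delta$ agrees with $T'$ on more than an $\eps+(\Delta+1)/|\F|$ fraction of the points. Fix $\tau_0$ and $\tau_1\ne0$, and condition on $v_2,v_3$ being linearly independent. This excludes probability at most $3/|\F|$. Now $(\tau_2,\tau_3)\mapsto\Gamma_v(\tau)$ parametrizes a uniformly random plane, on which $\Phi_v$ defines a polynomial of degree at most $\Delta$. Apply Theorem \ref{thm-LDT} with error $\eps/2$ to $T'$ and the best polynomial for each plane. It follows that $\Phi_v(\tau)=T'(\Gamma_v(\tau))$ with probability at most $3\eps/2+(\Delta+4)/|\F|$ in all. This covers the unexplained points, and the two bounds sum to at most $2\eps$.
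\end{proof}

\subsection{Polynomial Verifiers}
Let $|\F|=2^{Bt}$ for a large constant $B$. A \emph{polynomial verifier} draws a uniform random string $\rho$, which includes a seed $s\in\mc S$. The string determines
\begin{itemize}
\item a \emph{context} $J$ and points $p_1,\dots,p_Q\in\F^M$, where $Q=O(1)$ and $3\le M\le2^{O(t)}$;
\item a homogeneous $\F_2$-linear \emph{condition} on $\F_2^t\times\F^Q$;
\item questions $U_1,\dots,U_r$, the $i$th of which is attached to a fixed position $j_i\in[Q]$.
\end{itemize}
A \emph{proof} consists of a polynomial $\Pi_J$ on $\F^M$ for each context and $\F$-valued tables $a_1,\dots,a_r$. On the string $\rho$, the verifier \emph{accepts} $e\in\F_2^t$ if $(e,\Pi_J(p_1),\dots,\Pi_J(p_Q))$ satisfies the condition and $\Pi_J(p_{j_i})=a_i(U_i)$ for all $i$.

The verifier is \emph{complete in degree $d$} if, in the YES Case, some proof of degree at most $d$ makes it always accept the unit vector $e_sx$ of Proposition \ref{prop-cells}. It is \emph{sound} if there is a constant $c>0$ with the following property in the NO Case. For every constant $A$ and every large enough constant $B$, a proof of degree at most $\Delta=2^{At}$ makes it accept some light vector with probability at most $2^{-ct}$.

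\medskip\noindent
{\bf The Initial Verifiers.} Let $h\le2^t$ and $\mu\le\plog$. Both initial verifiers choose $s\in\mc S$, $\beta\in\F^\kappa$ and $\zeta\in\F^{2\mu}$ at random. They define $\lambda$ by $\langle\lambda,x\rangle=\sum_b\beta^b(e_sx)_b$, where $\beta^b=\prod_i\beta_i^{b_i}$. They use the points $(0,\zeta,0)$, $(u,\zeta,\zeta^h)$ and $(u,\zeta,0)$, and the condition
\begin{equation}\label{eq-cond}
\Dec_\Pi(u,\zeta)=\zeta^*\sum_b\beta^be_b .
\end{equation}
They differ in how they treat the seed.
\begin{itemize}
\item $\mc V_0$ uses Proposition \ref{prop-cells}(a) and takes $u=(s,\beta)$. It has a single context and no questions.
\item $\mc V_1$ takes $u=\beta$ and has context $s$. It has one question, $U_1=\zeta$, attached to the point $(0,\zeta,0)$.
\end{itemize}
By Lemma \ref{lem-dec}, both are complete in degree $\plog+2\mu h$. For $\mc V_1$ we use that the honest $\Pi_s(0,\zeta,0)$ does not depend on $s$.

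\begin{lemma}\label{lem-initial}
$\mc V_0$ and $\mc V_1$ are sound.
\end{lemma}
\begin{proof}
Fix $s$, and let $\Pi$ be the polynomial of the context. If $e\ne e_sx(\Pi)$, the two sides of \eqref{eq-cond} are different polynomials in $(\beta,\zeta)$, by Lemma \ref{lem-dec}. Their degrees are $2^{O((A+1)t)}$. Take a union bound over the $2^t$ vectors $e$. For large $B$, except with probability $2^{-t}$, no vector other than $e_sx(\Pi)$ is accepted.

For $\mc V_0$ the vector $x(\Pi)$ is independent of $s$, and Proposition \ref{prop-cells} finishes the proof. For $\mc V_1$ take $\eps=2^{-t/32}$. If $\Pi_s(0,\cdot,0)\notin\mc L(a_1)$, the check against $a_1$ passes with probability less than $\eps$. Otherwise $x(\Pi_s)$ is one of at most $2/\eps$ vectors which do not depend on $s$. The probability that $e_s$ maps one of these to a light vector is at most $(2/\eps)2^{-t/16}=2\eps$.
\end{proof}

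\noindent
{\bf Restriction.} Given a verifier, we define a new one with one more question. Fix distinct $\theta_1,\dots,\theta_Q\in\F$, and let $g$ be the curve of degree less than $Q$ with $g(\theta_j)=p_j$. The new verifier draws $\rho$, $v\in(\F^M)^3$ and $\tau\in\F^4$. Its context is $W=(\rho,v)$. Its points, in $\F^4$, are $(\theta_j,0,0,0)$ for $j\in[Q]$, and $\tau$. It keeps the old condition and questions on the first $Q$ positions, and attaches the new question $U_{r+1}=(J,\Gamma_v(\tau))$ to $\tau$. This uses $O(Mt)$ more random bits.

\begin{lemma}\label{lem-restrict}
If a verifier is sound and complete in degree $d$, its restriction is sound and complete in degree $Qd$.
\end{lemma}
\begin{proof}
For completeness take the polynomials $\Pi_J\circ\Gamma_v$ and the table $a_{r+1}(J,\cdot)=\Pi_J$.

For soundness, consider a proof $(\Phi_W),a_1,\dots,a_{r+1}$ and put $\eps=2^{-ct/2}$. For $l\le2/\eps$ let $\Pi_J^l$ be the $l$th member of $\mc L(a_{r+1}(J,\cdot))$, or zero if there is none. Apply Lemma \ref{lem-listdec} for each $\rho$. Outside an event of probability $2\eps$, passing the new check implies that $\Phi_W=\Pi_J^l\circ\Gamma_v$ for some $l$. Any accepted vector is then also accepted by the old verifier, on the string $\rho$ and the proof $(\Pi_J^l)_J,a_1,\dots,a_r$. So a light vector is accepted with probability at most $2\eps+(2/\eps)2^{-ct}=4\eps$.
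\end{proof}

\noindent
{\bf Degree Reduction.} This is the power substitution of \cite{DFKRS}. Take a sound verifier with $M=4$ which is complete in degree $1\le d\le2^{O(t)}$. Let $2\le\nu\le t$ and $H=\lceil(d+1)^{1/\nu}\rceil$. Replace each point $p$ by
\[
\iota(p)=(p_i^{H^j})_{i\in[4],\,0\le j<\nu}\in\F^{4\nu}.
\]
Writing exponents in base $H$ expresses any polynomial of degree at most $d$ as $\Pi\circ\iota$ with $\deg\Pi\le4\nu H$. So the new verifier is complete in degree $4\nu H$. Conversely $\deg(\Pi\circ\iota)\le H^\nu\deg\Pi$, and $H^\nu\le2^\nu(d+1)\le2^{O(t)}$. So it is sound.

\subsection{Proof of Theorem \ref{thm-star}}
A verifier obtained by a restriction, and complete in degree $d$, gives a linear star game as follows. Its rounds are the random strings $(W,\tau)$, its blocks are the contexts $W$, and $Z=\F$. The condition, and the points it involves, depend only on $W$. Let $Y_W$ be the $\F_2$-space of pairs $(e,\Phi)$ satisfying it, where $\Phi$ is a polynomial on $\F^4$ of degree at most $d$. The map $\pi_i$ evaluates $\Phi$ at the point to which $U_i$ is attached. The length is $O(td^4)$. Since $W$ determines $s$, completeness makes the game perfect. Soundness bounds its light value by $2^{-\Omega(t)}$. We use constantly many transformations, so one constant $B$ suffices for all of them.

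For (i), restrict $\mc V_0$ once, with $h=2$ and $\mu=\plog$. Here $M=\sigma+\kappa+4\mu=t\,\plog$ and $d=\plog$. So $R=t^2\,\plog$ and $D=t\,\plog$.

For (ii), restrict $\mc V_1$ once, using Proposition \ref{prop-cells}(a) and the same $h$ and $\mu$. Now $M=\kappa+4\mu=\plog$, so $R,D=t\,\plog$.

For (iii), use $\mc V_1$ with Proposition \ref{prop-cells}(b), $h=2^t$ and $\mu=\Theta((\log n)/t)$. Then $M=O((\log n)/t)$. After one restriction the randomness is $O(\log n)$ and the degree is $2^{O(t)}$. Put $\nu=\lfloor(\log n)^{\gamma/8}\rfloor$, and repeatedly apply a degree reduction followed by a restriction. Each such step adds one arm and $O(\nu t)=O(\log n)$ random bits. It replaces $\log d$ by at most $(\log d)/\nu+O(\log\nu)$. After $O(1/\gamma)$ steps $d=\nu^{O(1)}$, and after one more step $d=O(\nu)$. The length is then $O(t\nu^4)=O(\log n)$.

In each case the rounds can be listed, and the spaces $Y_W$ computed by linear algebra, in time $2^{O(R)}$ for the stated bound $R$. \qed

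\section{Construction of the Game over a Prime Field}\label{app-prime}
We prove Theorem \ref{thm-prime}. Let $p\in[t^C,2t^C]$ be prime, for a large constant $C$. Use (LC1) with $K=t^4$, and identify the space of linear solutions over $\F_p$ with $\F_p^m$.

A seed $s$ chooses an edge $(v,u)$, with each edge having at most twice its uniform probability. It independently chooses signs $\varsigma\in\{\pm1\}^\Sigma$ by Nisan's generator~\cite{Nisan}, which fools read-once branching programs of length $|\Sigma|$ and width $p$ to within $1/t$ using $O(\log^2(|\Sigma|pt))$ bits. Thus $s\in\{0,1\}^\sigma$ with $\sigma=\plog$. Define the linear form
\[
b_s(x)=\sum_a\varsigma_a\alpha_v(a).
\]
In the YES Case there is an $x$ with $\omega(x)=1$ and $b_s(x)=\pm1$ for all $s$.

\begin{lemma}\label{lem-LO}
In the NO Case, if $\omega(x)\ne0$ then $\Pr_s[|b_s(x)|\le40t]=O(1/t)$.
\end{lemma}
\begin{proof}
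By Lemma \ref{lem-lists}, $\alpha_v$ has at least $K$ nonzero entries except with probability $2/K$. In that case, for uniformly random signs, Fourier inversion and H\"older's inequality bound the probability of any one value of the sum by
\[
\frac1p\sum_{j\in\F_p}\prod_a\Big|\cos\frac{2\pi j\alpha_v(a)}p\Big|\le\frac1p\sum_{j\in\F_p}\Big|\cos\frac{2\pi j}p\Big|^K\le\frac1p+O(K^{-1/2})=O(t^{-2}).
\]
There are $80t+1$ relevant values. The event is decided by a program of width $p$ that keeps the partial sum, so the generator changes its probability by at most $1/t$.
\end{proof}

Extend $b_s$ multilinearly to $s\in\F_p^\sigma$. Apply Lemma \ref{lem-dec} with $h=2$, $\mu=\plog$, variables $(s,\beta)$ where $\beta$ is a single variable, and $\langle\lambda,x\rangle=b_s(x)+\beta\omega(x)$. Let $d=\plog$ be the degree it gives. For a random $\rho=(s,\beta,\zeta)\in\{0,1\}^\sigma\times\F_p\times\F_p^{2\mu}$, consider the condition
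\begin{equation}\label{eq-condp}
\Dec_\Pi((s,\beta),\zeta)=(b+\beta c)\,\zeta^*.
\end{equation}
It is linear in $b$, $c$ and three values of $\Pi$.

As in a restriction, pass a curve through the three points, choose $v\in(\F_p^M)^3$ and $\tau\in\F_p^4$, and put $W=(\rho,v)$ and $U=\Gamma_v(\tau)$. Here $M=\sigma+1+4\mu$. Let $Y_W$ consist of the triples $(b,c,\Phi)$, with $\Phi$ a polynomial on $\F_p^4$ of degree at most $\Delta=3d$, that satisfy \eqref{eq-condp} when the three values are read from $\Phi$. Let $\pi(b,c,\Phi)=\Phi(\tau)$. The size bounds are immediate. In the YES Case, take the polynomial $\Pi$ of Lemma \ref{lem-dec}, the labels $(b_s(x),1,\Pi\circ\Gamma_v)$ and the answers $a(U)=\Pi(U)$.

In the NO Case fix $c_0\ne0$ and a polynomial $\Pi$ of degree at most $\Delta$, and put $x=x(\Pi)$. For fixed $s$ and $b$, condition \eqref{eq-condp} with $c=c_0$ holds with probability $O(\Delta/p)$ unless $b=b_s(x)$ and $c_0=\omega(x)$. By Lemma \ref{lem-LO}, it therefore holds for some $|b|\le40t$ with probability $O(t\Delta/p+1/t)$.

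Since $t\ge\log n$ and $M,\Delta\le\plog$, a large constant $C$ makes this $O(1/t)$, and makes Lemma \ref{lem-listdec} applicable with $\eps=2^{-20}$. Apply that lemma to the table of answers, and take a union bound over its list as in Lemma \ref{lem-restrict}. The probability in the NO Case of Theorem \ref{thm-prime} is at most $2\eps+(2/\eps)\cdot O(1/t)\le2^{-18}$. \qed

\end{document}
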